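\documentclass[reqno]{amsart}

\usepackage[margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\w}{\mathfrak w}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\infl}{\operatorname{inf}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

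\begin{document}

\title[Stable maps between classifying spaces of compact Lie groups]{Stable maps between classifying spaces\\ of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $p$-adic homotopy type of the spectrum of stable maps from $BG$ to $BK$, for all compact Lie groups $G$ and $K$ and all primes $p$. For odd $p$ it is a product of Thom spectra over classifying spaces of Weyl groups, with one factor for each conjugacy class of homomorphisms from a $p$-toral subgroup of $G$ to $K$. At the prime $2$ we prove a similar formula, which also involves non-closed subgroups defined over $\Q(\sqrt{-7})$.

This extends the splitting of Ragnarsson, in which $G$ is finite, and the computation of Carlsson--Douglas--Dundas, in which $G$ is a torus and $K$ is trivial. As an application we describe the dual of $BG$ integrally.
\end{abstract}

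\maketitle

\section{Introduction}

The Segal conjecture, proved by Carlsson \cite{Carlsson} and extended in \cite{LMM,MSZ}, identifies the function spectrum $F(BG_+,\Sigma^\infty BK_+)$, for a finite group $G$ and a compact Lie group $K$, with the completion of a fixed-point spectrum at the augmentation ideal of the Burnside ring. Ragnarsson computed this completion in \cite[Theorem D]{Ragnarsson}. For a closed subgroup $P\le G$ and a continuous homomorphism $\varphi\colon P\to K$, let $W(P,\varphi)$ be the Weyl group in $G\times K$ of the graph of $\varphi$. His theorem splits the function spectrum as a wedge of the spectra $\Sigma^\infty BW(P,\varphi)_+$ with $P$ of prime power order, each completed at the prime dividing $|P|$, if there is one. At a single prime it reads
\begin{equation}\label{eq:finite}
 F(BG_+,\Sigma^\infty BK_+)^\wedge_p\simeq\bigvee_{\substack{[P,\varphi]\\ P\text{ a $p$-group}}}\bigl(\Sigma^\infty BW(P,\varphi)_+\bigr)^\wedge_p .
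\end{equation}
In this paper we remove the hypothesis that $G$ is finite.

When $G$ has positive dimension the completion theorem is false, and the known results are partial. The circle was treated by Nishida \cite{Nishida} and Ravenel \cite{Ravenel}. Feshbach \cite{Feshbach} and Bauer \cite{Bauer} showed that the completed Burnside ring has dense image in $\pi^0(BG_+)$, under a hypothesis that excludes certain quaternionic representations of the Weyl group. Minami \cite{Minami} proved a $p$-adic density theorem for stable maps $BG_+\to BK_+$ of degree zero, again with a restriction at $p=2$. Lee \cite{Lee} obtained $p$-adic splitting results for the dual $D(BG_+)$. Carlsson--Douglas--Dundas \cite{CDD} computed $D(BG_+)^\wedge_p$ completely for a torus $G$, and proposed the case of a general compact Lie group as a continuation.

Two difficulties appear in positive dimension. Subgroups accumulate, and their limits need not be closed. We therefore work with \emph{graphs}, meaning discrete $p$-toral subgroups $\Theta\le G\times K$ with $\Theta\cap K=1$. A graph has a subgroup $\Theta^\circ\cong(\Z/p^\infty)^r$ of finite index, and we call it \emph{toral} if $\Theta=\Theta^\circ$. To each graph we attach a spectrum $\bB(\Theta)$, an adjoint Thom spectrum of its Weyl group (Definition \ref{def:B}). Write
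\[ \bE=F(BG_+,\Sigma^\infty BK_+)^\wedge_p . \]
For a toral graph $\Delta$ and $m\ge0$, Definition \ref{def:block} provides a \emph{block} $\bX(\Delta,m)$ and a map $t\colon\bX(\Delta,m)\to\bE$. The block is the finite wedge of the $\bB(\Theta)$ over the conjugacy classes with $\Theta^\circ=\Delta$ and $|\Theta/\Delta|\le p^m$.

The skeleta of $BG$ give the groups $\pi_j(\bE/p)$ a profinite topology. A map from $\bE$ to a spectrum of finite type is \emph{continuous} if it is continuous on each of these groups. Our two structural theorems say that the blocks are independent, and that countably many of them suffice to approximate $\bE$.

\begin{maintheorem}[Retraction theorem]\label{mthm:retraction}
If $\Delta_1,\dots,\Delta_r$ are pairwise non-conjugate toral graphs, then $t\colon\bigvee_i\bX(\Delta_i,m)\to\bE$ has a continuous retraction for every $m$.
\end{maintheorem}

\begin{maintheorem}[Approximation theorem]\label{mthm:approximation}
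Let $\C$ be a dense collection of toral graphs (Definition \ref{def:dense}), and let open subgroups $U_j\le\pi_j(\bE/p)$ be given for finitely many $j$. Then there are a finite wedge $\bX$ of blocks $\bX(\Delta,m)$ with $\Delta\in\C$, and a continuous map $s\colon\bE\to\bX$, such that $1-ts$ carries $\pi_j(\bE/p)$ into $U_j$ for each of these $j$.
\end{maintheorem}

A toral graph $\Delta$ lies in a torus $\mathbb T$, and corresponds to a subspace of $\pi_1\mathbb T\otimes\Q_p$. We say that $\Delta$ is \emph{defined over} a subfield $\Bbbk\subseteq\Q_p$ if this subspace is spanned by vectors in $\pi_1\mathbb T\otimes\Bbbk$. The condition does not depend on $\mathbb T$. Theorems \ref{mthm:retraction} and \ref{mthm:approximation} lead to the main result.

\begin{maintheorem}\label{mthm:all}
Let $G$ and $K$ be compact Lie groups and $p$ a prime. Put $\Bbbk=\Q$ if $p$ is odd, and $\Bbbk=\Q(\sqrt{-7})\subset\Q_2$ if $p=2$. Then
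\[ F(BG_+,\Sigma^\infty BK_+)^\wedge_p\simeq\prod_{[\Theta]}\bB(\Theta), \]
where the product runs over the countably many conjugacy classes of graphs $\Theta$ such that $\Theta^\circ$ is defined over $\Bbbk$.
\end{maintheorem}

At odd primes, and often at $2$, the answer can be written with closed subgroups alone. Let $\w(P)$ be the Lie algebra of $N_G(P)/P$, regarded as a representation of $W(P,\varphi)$, and let $BW(P,\varphi)^{\w(P)}$ be its Thom spectrum. Let $\bar T$ be a maximal torus of $G$.

\begin{maintheorem}\label{mthm:closed}
Let $G$ and $K$ be compact Lie groups. Suppose that $p$ is odd, or that $p=2$ and the generalized quaternion group $Q_{16}$ is not a subquotient of $N_G(\bar T)/C_G(\bar T)$. Then
\[ F(BG_+,\Sigma^\infty BK_+)^\wedge_p\simeq\prod_{[P,\varphi]}\bigl(BW(P,\varphi)^{\w(P)}\bigr)^\wedge_p , \]
where the product runs over the conjugacy classes of pairs consisting of a closed $p$-toral subgroup $P\le G$ and a continuous homomorphism $\varphi\colon P\to K$.
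\end{maintheorem}

For finite $G$ both theorems reduce to \eqref{eq:finite}. The equivalences depend on choices, and we make no claim of naturality in $G$ or $K$. For $K=1$ we also determine the integral homotopy type (Corollary \ref{cor:dual}).

Several ideas in the proof come from earlier work. The reduction by transfer to a $p$-toral group, followed by approximation by finite subgroups, is Feshbach's method \cite{Feshbach}, and we use it in the language of \cite{BLO}. For a torus, the sorting of tom Dieck summands along the tower of finite subgroups appears in \cite{CDD}. The role of quaternion groups at $p=2$ was found in \cite{Feshbach,Bauer}. For $K=1$ and closed subgroups, Theorem \ref{mthm:retraction} is close to the splitting results of \cite{Lee}, and we claim no novelty for that case. The main new step is the slice argument behind Theorem \ref{mthm:approximation}.

\subsection*{Outline}
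Section \ref{sec:groups} contains the group theory, including the definition of $\bB(\Theta)$ and the construction of dense collections. Section \ref{sec:esht} collects the equivariant stable homotopy theory, and Section \ref{sec:splittings} gives two forms of the tom Dieck splitting. Theorems \ref{mthm:retraction} and \ref{mthm:approximation} are proved in Sections \ref{sec:retraction} and \ref{sec:approximation}. In Section \ref{sec:maps} we deduce Theorems \ref{mthm:all} and \ref{mthm:closed}.

\section{Subgroups and their Weyl groups}\label{sec:groups}

Fix a prime $p$. Until Corollary \ref{cor:dual}, all spectra are implicitly $p$-completed. For an abelian group $A$, let $A[n]$ be the subgroup of elements killed by $p^n$, and let $A[\infty]=\bigcup_nA[n]$.

A \emph{$p$-torus} of rank $r$ is a group isomorphic to $(\Z/p^\infty)^r$. The $p$-subtori of a $p$-torus $T$ correspond to the subspaces of $\operatorname{Hom}(\Z/p^\infty,T)\otimes\Q$. A group $S$ is \emph{discrete $p$-toral} if it has a normal $p$-torus $S^\circ$ of finite $p$-power index. In that case $S=FS^\circ$ for a finite subgroup $F$, subgroups and quotients of $S$ are discrete $p$-toral, and $S$ has finitely many conjugacy classes of subgroups of each finite order \cite[\S1]{BLO}. A compact Lie group is \emph{$p$-toral} if its identity component is a torus of $p$-power index.

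We use the following standard facts about a compact Lie group $L$ (see \cite{Bredon,tomDieck}).
\begin{itemize}
\item Closed subgroups satisfy the descending chain condition.
\item A finite group has finitely many conjugacy classes of homomorphisms to $L$.
\item For $H\le L$ finite and $M\le L$ closed, the components of $(L/M)^H$ are orbits of the identity component of $C_L(H)$.
\item Let $N$ be the preimage, in the normalizer of a maximal torus, of a Sylow $p$-subgroup of the Weyl group. Then $\chi(L/N)$ is prime to $p$, so every finite $p$-subgroup of $L$ fixes a point of $L/N$. We call $N$ a \emph{maximal $p$-toral subgroup}.
\end{itemize}

\subsection{Slices and discretizations}

\begin{lemma}\label{lem:slice}
Let $S$ be discrete $p$-toral, let $A\le S^\circ$ be normal in $S$, and let $F\le S$ be finite with $FS^\circ=S$. For every large $k$ there is a subgroup $R\le S$ containing $F$ such that $RA=S$ and $R\cap A=A[k]$.
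\end{lemma}
\begin{proof}
Maschke's theorem gives a normal $p$-torus $C$ with $CA^\circ=S^\circ$ and $C\cap A^\circ$ finite. Then $FC\cap A$ is finite, and we take $R=FCA[k]$.
\end{proof}

We call $R$ a \emph{slice}. A Lie group is \emph{ind-compact} if it is the union of an increasing sequence of compact open subgroups. Compact Lie groups and discrete $p$-toral groups are examples.

\begin{definition}
Let $Z$ be a normal torus in a compact Lie group $L$. A \emph{discretization} of $L$ along $Z$ is a subgroup $L^\delta=JZ[\infty]$, where $J\le L$ is closed, $JZ=L$ and $J\cap Z$ is finite. We topologize it as the ind-compact group $\bigcup_nJZ[n]$.
\end{definition}

\begin{lemma}\label{lem:acyclic}
Discretizations exist. For every discretization and every finite $p$-subgroup $H\le L$, the space $\hocolim_n(L/JZ[n])^H$ has the mod $p$ homology of a point. In particular it is non-empty and connected.
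\end{lemma}
\begin{proof}
The torus $Z$ is central in the identity component of $L$. Let $J'$ be generated by the commutator subgroup of that component and an $L$-invariant central subtorus complementary to $Z$ up to finite intersection. Then $L/J'$ is an extension of $\pi_0L$ by a torus. The extension class is killed by $e=|\pi_0L|$, so it comes from the $e$-torsion of the torus. Hence $L/J'$ has a finite subgroup meeting every component, and we let $J$ be its preimage.

For any discretization, $L/J$ is an $H$-equivariant torsor under $Z'=Z/(J\cap Z)$. By cofinality we may replace the spaces $L/JZ[n]$ by the quotients of $L/J$ by $Z'[n]$. The $n$th quotient is the torsor obtained by pushing out along $p^n\colon Z'\to Z'$. Since $|H|$ kills $H^1(H;Z')$, it has an $H$-fixed point for large $n$. With this point as origin, the system of fixed sets becomes
\[ Z'^H\xrightarrow{p}Z'^H\xrightarrow{p}\cdots . \]
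The norm map $Z'\to Z'^H$ shows that $|H|$ kills $\pi_0(Z'^H)$. So $Z'^H$ is the product of a torus and a finite $p$-group, and its reduced mod $p$ homology dies in the colimit.
\end{proof}

If $L$ is $p$-toral and $Z$ is its identity component, the proof yields a finite $p$-group $J$. A discretization with such a $J$ is called a \emph{discrete approximation} of $L$. By the lemma, it contains a conjugate of every finite $p$-subgroup of $L$. Hence any two discrete approximations are conjugate.

In general, let $N_J$ be a maximal $p$-toral subgroup of $J$, with discrete approximation $S_J$. We call $S_JZ[\infty]$, with the discrete topology, a \emph{Sylow subgroup} of $L^\delta$. It is a discrete approximation of $N_JZ$.

\subsection{Graphs}

Fix compact Lie groups $G$ and $K$, and put $\Gamma=G\times K$. Let $\Delta$ be an abelian graph. Throughout, $A$ denotes its isomorphic image in $G$. The closed subgroups $N_\Gamma(\Delta[k])$ decrease with $k$, so
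\begin{equation}\label{eq:normalizer}
 N_\Gamma(\Delta[k])=N_\Gamma(\Delta)\quad\text{for all large }k.
\end{equation}
Let $G_\Delta$ be the image of $N_\Gamma(\Delta)$ in $G$. It is closed, and contains $C_G(A[k])$ for large $k$.

If $\Delta$ is toral, the closure $Z=\bar A$ is a normal torus in $G_\Delta$. We choose a discretization $G_\Delta^\delta=JZ[\infty]$ for one $\Delta$ in each conjugacy class, and transport it to the others by conjugation. All our results hold for any such choice. Let $\Gamma_\Delta^\delta$ be the normalizer of $\Delta$ in $G_\Delta^\delta\times K$. It is ind-compact and contains $\Delta$ as a discrete normal subgroup.

\begin{lemma}\label{lem:classes}
Let $\Delta$ be a toral graph. Every graph $\Theta$ with $\Theta^\circ=\Delta$ is conjugate under $N_\Gamma(\Delta)$ to a subgroup of $\Gamma^\delta_\Delta$. Two such subgroups of $\Gamma^\delta_\Delta$ that are conjugate in $\Gamma$ are conjugate in $\Gamma^\delta_\Delta$.
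\end{lemma}
\begin{proof}
Write $\Theta=F\Delta$ with $F$ finite. Put $\Lambda=N_\Gamma(\Delta)$, and let $\Lambda_n\le\Lambda$ be the preimage of $JZ[n]$, so that $\Lambda/\Lambda_n=G_\Delta/JZ[n]$. By Lemma \ref{lem:acyclic}, $F$ fixes a point of some $\Lambda/\Lambda_n$. This proves the first claim.

Suppose that $\Theta$ and $\gamma^{-1}\Theta\gamma$ are two such subgroups of $\Gamma^\delta_\Delta$. Then $\gamma\in\Lambda$. By Lemma \ref{lem:acyclic}, the cosets $\Lambda_n$ and $\gamma\Lambda_n$ lie in the same component of $(\Lambda/\Lambda_n)^F$ for large $n$. So $\gamma\in c\Lambda_n$ for some $c$ in the identity component of $C_\Lambda(F)$. A connected group normalizing $\Delta$ centralizes it, and therefore $c$ centralizes $\Theta$.
\end{proof}

Thus the conjugacy classes of graphs with $\Theta^\circ$ conjugate to $\Delta$ correspond to the conjugacy classes of finite $p$-subgroups of $\Gamma^\delta_\Delta/\Delta$ that inject into $G^\delta_\Delta/A$.

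\begin{definition}\label{def:B}
Let $\Theta$ be a graph, conjugated into $\Gamma^\delta_\Delta$, where $\Delta=\Theta^\circ$. Its \emph{Weyl group} is $W=N_{\Gamma^\delta_\Delta}(\Theta)/\Theta$. Let $\w$ be the quotient of the Lie algebra of $W$ by that of $C_K(\Theta)$. Write $W$ as an increasing union of compact open subgroups $W_n$, and set
\[ \bB(\Theta)=\holim_n BW_n^{\w}, \]
where the limit is taken along the transfers of the finite covers $BW_n\to BW_{n+1}$.
\end{definition}

Call a toral graph $\Delta$ \emph{geometric} if its closure satisfies $\bar\Delta[\infty]=\Delta$ and $\bar\Delta\cap K=1$.

\begin{lemma}\label{lem:geometric}
Taking closures gives a bijection from the conjugacy classes of graphs $\Theta$ with $\Theta^\circ$ geometric to the conjugacy classes of pairs $(P,\varphi)$ in Theorem \ref{mthm:closed}. Under this bijection, $\bB(\Theta)\simeq BW(P,\varphi)^{\w(P)}$.
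\end{lemma}
\begin{proof}
Geometric toral graphs correspond to the tori of $\Gamma$ that meet $K$ trivially. Fix one, $\Delta$. The pairs $(P,\varphi)$ whose graph has identity component $\bar\Delta$ correspond to the finite $p$-subgroups of $N_\Gamma(\bar\Delta)/\bar\Delta$ that inject into $G_\Delta/Z$, and the correspondence preserves Weyl groups. The maps
\[ \Gamma^\delta_\Delta/\Delta\to N_\Gamma(\bar\Delta)/\bar\Delta\qquad\text{and}\qquad G^\delta_\Delta/A\to G_\Delta/Z \]
are surjections of compact Lie groups. Both kernels are isomorphic to $(G^\delta_\Delta\cap Z)/Z[\infty]$, which is finite of order prime to $p$. By Sylow's theorem, such a surjection induces a bijection on conjugacy classes of finite $p$-subgroups. By the Frattini argument, the induced maps of Weyl groups are surjective with finite kernels of order prime to $p$. They therefore induce $p$-adic equivalences of Thom spectra.
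\end{proof}

\subsection{Dense collections}

For an abelian graph $\Delta$, let $\Delta^\square$ be the product of the closures of its images in $G$ and in $K$. This is an abelian subgroup of $\Gamma$ containing $\Delta$.

\begin{definition}\label{def:dense}
A conjugation-invariant collection $\C$ of toral graphs is \emph{dense} if it has the following property. For every toral graph $\Delta$, every $l\ge1$, and every subgroup $\Pi\le N_\Gamma(\Delta)$ that acts on $\Delta$ through a finite $p$-group, there is a $\Delta'\in\C$ normalized by $\Pi$ with $\Delta'\le\Delta^\square$ and $\Delta'[l]=\Delta[l]$.
\end{definition}

The last condition implies that $\Delta'$ and $\Delta$ have the same rank.

\begin{proposition}\label{prop:dense}
The toral graphs defined over the field $\Bbbk$ of Theorem \ref{mthm:all} form a dense collection. Under the hypothesis of Theorem \ref{mthm:closed}, so do the geometric toral graphs. Both collections have countably many conjugacy classes.
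\end{proposition}
\begin{proof}
Countability holds because every toral graph is conjugate into a fixed maximal torus of $\Gamma$.

Let $\pi$ be a finite $p$-group. By Roquette's theorem \cite{Roquette}, each simple factor of $\Q\pi$ is a matrix algebra over a division algebra of one of two kinds. The first is a subfield $F$ of a $p$-power cyclotomic field. The second is the Hamilton quaternion algebra over $F=\Q(\zeta+\zeta^{-1})$, with $\zeta$ of order $2^{n-1}\ge4$, and it occurs only if $Q_{2^n}$ is a subquotient of $\pi$.

In each case $p$ is totally ramified in $F$, so $F\otimes\Q_p$ is a field. The Hamilton quaternions over $\Q_2$ form a division algebra. If $n\ge4$ then $\sqrt2\in F$, so $F(\sqrt{-7})$ contains $\sqrt{-14}$. This field splits the quaternions, because $(i+2j+3k)^2=-14$. It follows that simple $\Bbbk\pi$-modules remain simple over $\Q_p$. The same holds with $\Q$ in place of $\Bbbk$ if $\pi$ has no subquotient $Q_{16}$.

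Now let $\Delta$, $l$ and $\Pi$ be given. The group $\Pi$ acts on $\Delta$, and hence on $\bar\Delta$, through a finite $p$-group $\pi$ that acts faithfully. Put $V=\pi_1\bar\Delta\otimes\Bbbk$, and let $U\subseteq V\otimes_\Bbbk\Q_p$ be the invariant subspace corresponding to $\Delta$. By the previous paragraph and semisimplicity, $U=g(U_0\otimes_\Bbbk\Q_p)$ for a submodule $U_0\subseteq V$ and a $\pi$-automorphism $g$ of $V\otimes_\Bbbk\Q_p$. Choose $g'\in\operatorname{End}_\pi(V)$ so close to $g$ that $g'g^{-1}$ is an automorphism of $\pi_1\bar\Delta\otimes\Z_p$ congruent to the identity modulo $p^l$. Then $\Delta'=g'g^{-1}(\Delta)$ is defined over $\Bbbk$, is normalized by $\Pi$, and has $\Delta'[l]=\Delta[l]$. It is a graph because $\Delta'[1]\cap K=1$.

By the Frattini argument, $\pi\le N_G(A)/C_G(A)$ is a subquotient of $N_G(\bar T)/C_G(\bar T)$. So under the hypothesis of Theorem \ref{mthm:closed} we may take $\Delta'$ to be defined over $\Q$, which means that $\Delta'=\bar\Delta'[\infty]$. Then $\bar\Delta'\cap K$ has no element of order $p$, and is therefore finite of order prime to $p$. Let $u\equiv1\pmod{p^l}$ be a multiple of its order. The endomorphism $(a,b)\mapsto(a,b^u)$ of $\Delta^\square$ commutes with $\Pi$, fixes $\Delta^\square[l]$, and is bijective on $\Delta^\square[\infty]$. It carries $\bar\Delta'$ to a torus meeting $K$ trivially, and so carries $\Delta'$ to a geometric toral graph with the required properties.
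\end{proof}

\section{Equivariant stable homotopy theory}\label{sec:esht}

Our reference for genuine equivariant spectra is \cite{LMS}. For an ind-compact group $L=\bigcup L_n$ we work in the limit of the $\infty$-categories of genuine $L_n$-spectra; compare \cite{DHLPS}. Let $\F_p$ be the family of \emph{finite} $p$-subgroups, and $\F_{\le m}$ the family of those of order at most $p^m$. For a based $L$-space $X$, put
\[ E(L,X)=\holim_n F(E\F_{p+},\Sigma^\infty X)^{L_n}. \]
An unbased space is first given a disjoint basepoint. If $L$ is a finite $p$-group, then $E(L,X)=(\Sigma^\infty X)^L$.

The functor $E(L,-)$ inverts the maps that are weak equivalences on the fixed points of all finite $p$-subgroups, and we consider $L$-spaces up to such maps. We call $X$ \emph{tame} if all these fixed-point spaces have the homotopy type of complexes with finite skeleta.

\subsection{Change of groups}

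A continuous homomorphism $L'\to L$ induces a map $E(L,X)\to E(L',X)$. We write it as $\res$ for an injection and as $\infl$ for a surjection. For a finite normal $p$-subgroup $B\le L$, geometric fixed points give a map
\[ \Phi^B\colon E(L,X)\to E(L/B,X^B). \]
It commutes with restriction and is left inverse to $\infl\colon E(L/B,X^B)\to E(L,X)$.

Suppose that $L$ acts on a closed manifold $Q$ through a compact Lie group. The Pontryagin--Thom construction gives a stable $L$-map $\tau_Q\colon\Sph\to\Sigma^\infty Q_+$, and by construction $\Phi^B\tau_Q=\tau_{Q^B}$. The composite of $\tau_Q$ with $\Sigma^\infty Q_+\to\Sph$ has degree $\chi(Q^H)$ on geometric $H$-fixed points. If $Q=L/M$, precomposition with $\tau_Q$ defines the transfer $\tr_M^L\colon E(M,X)\to E(L,X)$. It is natural in $X$, and commutes with pullback along any $L'\to L$ for which $L'$ acts transitively on $Q$. For compact groups, transfers are transitive and satisfy the double coset formula \cite[Chapter IV]{LMS}.

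\begin{lemma}\label{lem:replace}
Let $L^\delta=JZ[\infty]$ be a discretization of $L$, with Sylow subgroup $S$.
\begin{enumerate}
\item[(a)] For every $L$-space $X$, restriction $E(L,X)\to E(L^\delta,X)$ is an equivalence.
\item[(b)] Let $A\le Z[\infty]$ be normal in $L$. For $L^\delta/A$-spaces $X$, restriction $E(L^\delta/A,X)\to E(S/A,X)$ has a retraction that is natural in $X$ and commutes with inflation to $L^\delta$ and $S$. Every finite $p$-subgroup of $L^\delta/A$ is conjugate into $S/A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map in (a) is induced by $E\F_p\times\hocolim_nL/JZ[n]\to E\F_p$. By Lemma \ref{lem:acyclic} this is a mod $p$ homology equivalence on all fixed-point spaces. Its suspension is therefore a mod $p$ equivalence on all geometric fixed points, and so a mod $p$ equivalence of $L$-spectra.

For (b), put $N^\delta=N_JZ[\infty]$. The finite normal $p$-subgroup $J\cap Z[\infty]$ of $J$ lies in $N_J$. So $Q=L^\delta/N^\delta$ equals $J/N_J$, and $L^\delta$ acts on it through the compact group $L^\delta/Z[\infty]$. For every finite $p$-subgroup $H$ of $L^\delta/A$ we have $\chi(Q^H)\equiv\chi(Q)\not\equiv0\pmod p$. Hence the self-map $u=\tr\circ\res$ of $E(L^\delta/A,X)$ defined by $Q$ is an equivalence, and $u^{-1}\tr$ is a retraction of the restriction to $N^\delta/A$. Also $Q^H\ne\emptyset$, so $H$ is conjugate into $N^\delta/A$.

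The group $N^\delta/A$ is the union of the images of the $p$-toral groups $N_JZ[n]$. The images of the groups $S_JZ[n]$ are discrete approximations of these, and their union is $S/A$. By (a), restriction from $N^\delta/A$ to $S/A$ is an equivalence. By Lemma \ref{lem:acyclic}, $H$ is conjugate into $S/A$. All the maps used are natural in $X$ and commute with inflation.
\end{proof}

\subsection{Towers and continuity}

Write $V_j(D)=\pi_j(D/p)$. A $p$-complete spectrum $D$ has \emph{finite type} if it is bounded below and every $V_j(D)$ is finite.

\begin{lemma}\label{lem:tower}
If $(D_n)$ is a tower of spectra of finite type, then $[C,\holim_n D_n]\cong\lim_n[C,D_n]$ for every spectrum $C$.
\end{lemma}
\begin{proof}
The group $[C,D_n]$ is the limit of the finitely generated $\Z_p$-modules $[C',D_n]$ over the finite subspectra $C'\subseteq C$. So $([C,D_n])_n$ is a tower of compact groups and continuous maps, and its $\lim^1$ vanishes.
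\end{proof}

Maps into such a limit can thus be constructed and compared level by level, in the homotopy category.

If $S$ is discrete $p$-toral and $X$ is tame, then $V_jE(S,X)$ is the limit of the finite groups $V_jE(F,X)$ over the finite subgroups $F\le S$. We give it the limit topology. A map is \emph{continuous} if it is so on each $V_j$, where finite groups are discrete. A map induced by a compatible family of maps between towers of finite type is continuous.

\subsection{Classifying spaces}

Let $C$ be a compact normal subgroup of an ind-compact group $\Lambda$. Let $\mathcal E(\Lambda,C)$ be the universal space for the family of finite $p$-subgroups of $\Lambda$ that meet $C$ trivially. Let $H\le\Lambda/C$ be a finite $p$-subgroup. Then $(\mathcal E(\Lambda,C)/C)^H$ is the disjoint union of the spaces $BC_C(\tilde H)$, over the finitely many $C$-conjugacy classes of subgroups $\tilde H\le\Lambda$ mapping isomorphically to $H$ \cite{LashofMay}. In particular $\mathcal E(\Lambda,C)/C$ is tame. The homotopy orbit space of this fixed set under the Weyl group of $H$ is the disjoint union of the $BW_\Lambda(\tilde H)$, over the $\Lambda$-conjugacy classes of such $\tilde H$.

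Put $Y=\mathcal E(\Gamma,K)/K$. This $G$-space is equivalent, in our sense, to the classifying $G$-space $B(G,K)$ for principal $K$-bundles. We use the Segal conjecture in the following form.

\begin{theorem}[\cite{Carlsson,LMM,MayMcClure,MSZ}]\label{thm:segal}
For a finite $p$-group $H$ and a compact Lie group $K$, the map from the $H$-fixed points of $\Sigma^\infty B(H,K)_+$ to its homotopy fixed points $F(BH_+,\Sigma^\infty BK_+)$ is a $p$-adic equivalence.
\end{theorem}

So $\Sigma^\infty Y_+\to F(EG_+,\Sigma^\infty Y_+)$ becomes an equivalence on applying $F(E\F_{p+},-)$. Since $E\F_p\times EG\simeq EG$, we obtain
\begin{equation}\label{eq:borel}
 E(L,Y)\simeq F(BL_+,\Sigma^\infty BK_+)
\end{equation}
for all closed $L\le G$, compatibly with restrictions and transfers. In particular $E(G,Y)\simeq\bE$. The skeleta of $BL$ make $V_jE(L,Y)$ a second countable profinite group. Restrictions and transfers are continuous, because they are induced by stable maps between classifying spaces.

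Let $\Delta$ be an abelian graph with image $A$. Let $L$ be an ind-compact group with a continuous injection into $G_\Delta$, containing $A$ as a discrete subgroup. Put $\tilde L=N_{L\times K}(\Delta)$ and $C=C_K(\Delta)$, so that $\tilde L/\Delta$ is an extension of $L/A$ by $C$. Define the tame $L/A$-space
\[ Y_\Delta=\mathcal E(\tilde L/\Delta,C)/C . \]
The construction is compatible with shrinking $L$. The principal $K$-bundle $(L\times K)\times_{\tilde L}\mathcal E(\tilde L/\Delta,C)$ over $Y_\Delta$ is classified by an $L$-map $Y_\Delta\to Y$. We also write $\infl$ for inflation followed by this map. The universal properties give three facts.
\begin{enumerate}
\item[(Y1)] If $\Delta$ is finite, then $Y_\Delta$ is the component of $Y^A$ indexed by $\Delta$. Indeed, $\mathcal E(\Gamma,K)^\Delta$ is a model for $\mathcal E(\tilde L/\Delta,C)$.
\item[(Y2)] There is an $L/A^\circ$-map $Y_\Delta\to Y_{\Delta^\circ}$ over $Y$, because $\tilde L$ normalizes $\Delta^\circ$ and $C$ acts freely on $\mathcal E(\tilde L/\Delta,C)$.
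\item[(Y3)] Suppose that $L$ is discrete, that $R\le L$ satisfies $RA=L$ and $R\cap A=A[k]$, and that $N_{L\times K}(\Delta[k])=\tilde L$. Then $N_{R\times K}(\Delta[k])/\Delta[k]\to\tilde L/\Delta$ is an isomorphism. So $Y_{\Delta[k]}\simeq Y_\Delta$ over $Y$, as spaces with an action of $R/A[k]=L/A$.
\end{enumerate}

\section{Two forms of the tom Dieck splitting}\label{sec:splittings}

For a compact Lie group $L$ and a based $L$-space $X$, the tom Dieck splitting \cite[V.11]{LMS} is an equivalence
\[ (\Sigma^\infty X)^L\simeq\bigvee_{(H)}\Sigma^\infty(S^{\w}\wedge X^H)_{hW_LH}, \]
natural in $X$, where $\w$ is the Lie algebra of $W_LH=N_L(H)/H$. It does not commute with restriction to subgroups. We record two statements that survive passage to the limit over restrictions.

\subsection{Bounded isotropy}

\begin{proposition}\label{prop:bounded}
Let $\Lambda$ be a discrete $p$-toral group, or a group $L^\delta/A$ as in Lemma \ref{lem:replace}. Let $X$ be a tame based $\Lambda$-space such that $X^H$ is contractible for all finite $p$-subgroups of order greater than $p^m$.
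\begin{enumerate}
\item[(a)] For each family $\F\subseteq\F_p$, the map $E(\Lambda,X\wedge E\F_+)\to E(\Lambda,X)$ has a retraction.
\item[(b)] There is an equivalence
\[ E(\Lambda,X)\simeq\bigvee_{(H)}\holim_n\Sigma^\infty(S^\w\wedge X^H)_{hW_n}. \]
Here $H$ runs over the finitely many conjugacy classes in $\F_{\le m}$, the $W_n$ are compact open subgroups exhausting $W_\Lambda H$, and the limits are along transfers.
\item[(c)] The spectrum $E(\Lambda,X)$ has finite type.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\Lambda=\bigcup\Lambda_n$. Both $\Lambda_n$ and $\Lambda$ have finitely many conjugacy classes in $\F_{\le m}$; for $\Lambda=L^\delta/A$ this follows from Lemma \ref{lem:replace}(b). Replace $X$ by $X\wedge E\F_{\le m+}$.

We claim that $(\Sigma^\infty X)^{\Lambda_n}\to E(\Lambda_n,X)$ is an equivalence. Each skeletal quotient of $X$ is a finite wedge of spaces induced from finite $p$-subgroups. By the Wirthm\"uller isomorphism their suspension spectra are also coinduced from these subgroups, so the claim holds for the skeleta of $X$. If $X$ has cells only in dimensions at least $d$, then both sides are $(d-2)$-connected. For the right side this holds because, by Lemma \ref{lem:replace}(b) with $Z=1$, it is a retract of the limit of a tower of fixed-point spectra for finite groups. The claim follows.

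By the tom Dieck splitting, the spectra $E(\Lambda_n,X\wedge E\F_+)$ have finite type, and the connecting maps
\[ E(\Lambda_n,X\wedge\widetilde E\F)\to\Sigma E(\Lambda_n,X\wedge E\F_+) \]
are null. By Lemma \ref{lem:tower} the connecting map for $\Lambda$ is null. This proves (a).

For (b), filter by families and apply (a). We may then assume that $X^{H'}$ is contractible unless $H'$ is $\Lambda$-conjugate to a given $H$. For a conjugate $H'\le\Lambda_n$, consider
\[ \psi^n_{H'}=\Phi^{H'}\circ\res\colon E(\Lambda_n,X)\to E(W_{\Lambda_n}H',X^{H'})\simeq\Sigma^\infty(S^\w\wedge X^{H'})_{hW_{\Lambda_n}H'}. \]
The last equivalence is the Adams isomorphism, which takes restrictions to transfers. The product of the $\psi^n_{H'}$ over the finitely many $\Lambda_n$-classes of such $H'$ is an equivalence; this is the usual identification of a layer of the isotropy filtration \cite[Chapter V]{LMS}. Choose $n'$ so that all these $H'$ are conjugate to $H$ in $\Lambda_{n'}$. Then restriction from $\Lambda_{n'}$ to $\Lambda_n$ is null on the fibre of $\psi^{n'}_H$. So the fibres of the split surjections $\psi^n_H$ form a pro-trivial tower, and $\holim_n\psi^n_H$ is an equivalence.

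For (c), Lemma \ref{lem:replace}(b) lets us assume that $\Lambda$ is discrete $p$-toral. Then so is $W=W_\Lambda H$, and we take $W_n=FW^\circ[n]$ with $F$ finite. The Lyndon--Hochschild--Serre spectral sequence bounds the dimension of each $H_i(W_n;\mathbb F_p)$ independently of $n$. The homotopy orbit spectral sequence then bounds the order of $V_j(\Sigma^\infty X^H_{hW_n})$ independently of $n$. A limit of a tower of finite groups of bounded order is finite.
\end{proof}

\subsection{Sorting by intersection with the torus}

Let $F$ be a finite $p$-group with an abelian normal subgroup $U$. Let $X$ be a tame unbased $F$-space such that $U$ acts trivially on $\pi_0X^B$ for all $B\le U$. A \emph{type} is a pair $\eta=(B,c)$, where $B\le U$ and $c$ is a component of $X^B$. Its stabilizer $F_\eta$ contains $U$. Write $\F(U/B)$ for the family of finite subgroups meeting $U/B$ trivially, and put
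\[ D_\eta=E\bigl(F_\eta/B,\;c\times E\F(U/B)\bigr),\qquad \iota_\eta=\tr_{F_\eta}^F\circ\infl\colon D_\eta\to E(F,X). \]

\begin{lemma}\label{lem:types}
\begin{enumerate}
\item[(a)] The maps $\iota_\eta$ give an equivalence $\bigvee_{[\eta]}D_\eta\simeq E(F,X)$, where the wedge runs over the conjugacy classes of types.
\item[(b)] Let $F'\le F$ satisfy $F'U=F$, and put $U'=U\cap F'$. Let $\eta'$ be the type for $(F',U')$ consisting of $B'=B\cap F'$ and the component $c'$ of $X^{B'}$ containing $c$. Then $\res^F_{F'}\circ\iota_\eta$ factors through $\iota_{\eta'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tom Dieck splitting of $E(F,X)$ has one summand for each conjugacy class of pairs $(H,d)$, where $d$ is a component of $X^H$. If $M$ is the stabilizer of the pair, the summand is included by
\[ \tr_M^F\circ\infl\colon E(M/H,\,d\times E(M/H))\to E(F,X). \]
The pair determines a type $\eta=(H\cap U,c)$ with $d\subseteq c$, and $M\le F_\eta$. The summands of $D_\eta$ are indexed by the $F_\eta$-classes of pairs of type $\eta$. Transfers are transitive and commute with inflation, so $\iota_\eta$ identifies these with the corresponding summands of $E(F,X)$. This proves (a).

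In (b) we have $F'F_\eta=F$, so the double coset formula has one term. With $M=F'\cap F_\eta$, it expresses $\res\circ\iota_\eta$ as restriction to $M/B'$, followed by inflation to $M$ and transfer to $F'$. We have $M\le F'_{\eta'}$, and there is an $M/B'$-map $c\times E\F(U/B)\to c'\times E\F(U'/B')$ over $X$. Commuting the transfer from $M$ to $F'_{\eta'}$ past the inflation gives the factorization.
\end{proof}

We call $\eta'$ the \emph{restriction} of $\eta$.

Let $S$ be discrete $p$-toral, and put $T=S^\circ$. Write $S=FT$ with $F$ finite, and put $S_n=FT[n]$. We consider only $n$ so large that $S_n\cap T=T[n]$. Let $X$ be a tame $S$-space. The divisible group $T$ acts trivially on the finite sets $\pi_0X^B$, so Lemma \ref{lem:types} applies to $(S_n,T[n])$. We say that its types have \emph{level} $n$.

Let $\eta$ be a conjugacy class of types of level $l$. For $n\ge l$, project $E(S_n,X)$ onto the summands whose types restrict into $\eta$. By Lemma \ref{lem:types}(b) these projections commute with restriction. They define continuous idempotents $e_\eta$ of $E(S,X)$. At each level the $e_\eta$ sum to $1$, and $e_\zeta=e_\eta e_\zeta$ if $\zeta$ restricts to $\eta$.

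\begin{lemma}\label{lem:continuous}
For a tame $S$-space $X$, the map $E(S,X\times E\F_{\le m})\to E(S,X)$ has a continuous retraction.
\end{lemma}
\begin{proof}
Let $\F$ be the family of finite subgroups $H$ with $|H\cap T|\le p^m$. Then $E(S_n,X\times E\F)$ is the wedge of the summands of $E(S_n,X)$ whose types $(B,c)$ have $|B|\le p^m$. For $n>m$, a subgroup $B\le T$ has $|B|\le p^m$ if and only if $|B[n]|\le p^m$. So the projections onto these summands commute with restriction, and give a continuous retraction of $E(S,X\times E\F)\to E(S,X)$. By Proposition \ref{prop:bounded}, $E(S,X\times E\F)$ has finite type and retracts onto $E(S,X\times E\F_{\le m})$.
\end{proof}

\section{The retraction theorem}\label{sec:retraction}

In this section we construct the blocks, and separate them from one another by geometric fixed points at large finite subgroups.

\begin{definition}\label{def:block}
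For a toral graph $\Delta$ with image $A$, put
\[ \bX(\Delta,m)=E(G^\delta_\Delta/A,\;Y_\Delta\times E\F_{\le m}). \]
Using Lemma \ref{lem:replace}(a) and \eqref{eq:borel}, define $t$ as the composite
\[ \bX(\Delta,m)\xrightarrow{\infl}E(G^\delta_\Delta,Y)\simeq E(G_\Delta,Y)\xrightarrow{\tr}E(G,Y)\simeq\bE . \]
\end{definition}

The maps $t$ are compatible with increasing $m$, and $\bX(\Delta,-1)=0$. Conjugating $\Delta$ and $G^\delta_\Delta$ by an element of $\Gamma$ replaces the block by an equivalent spectrum over $\bE$.

\begin{lemma}\label{lem:block}
Blocks have finite type. For $-1\le m\le m'$, the cofibre of $\bX(\Delta,m)\to\bX(\Delta,m')$ is the finite wedge of the $\bB(\Theta)$ over the conjugacy classes of graphs with $\Theta^\circ=\Delta$ and $p^m<|\Theta/\Delta|\le p^{m'}$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:bounded} to $(Y_\Delta\times E\F_{\le m'})_+\wedge\widetilde E\F_{\le m}$. Let $H\le G^\delta_\Delta/A$ be a $p$-subgroup with $p^m<|H|\le p^{m'}$. For large $n$, the group $W_n$ has the same orbits on the finite set $\pi_0Y_\Delta^H$ as the whole Weyl group of $H$. These orbits correspond to the conjugacy classes of lifts $\Theta/\Delta\le\Gamma^\delta_\Delta/\Delta$ of $H$. The component of $(Y^H_\Delta)_{hW_n}$ belonging to $\Theta$ is the classifying space of the preimage of $W_n$ in the Weyl group of $\Theta$. That Weyl group maps to the Weyl group of $H$ with kernel $C_K(\Theta)$ and open image, so the two meanings of $\w$ agree. The limit over $n$ is therefore $\bB(\Theta)$, and Lemma \ref{lem:classes} identifies the index set.
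\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:retraction}]
Order the $\Delta_i$ by non-decreasing rank, and write $t_i$ for the map on $\bX(\Delta_i,m)$. It suffices to find continuous maps $r_i\colon\bE\to\bX(\Delta_i,m)$ with $r_it_i=1$ and $r_it_j=0$ for $j<i$, since the matrix $(r_it_j)$ is then invertible.

Fix $i$, and put $\Delta=\Delta_i$ and $L=G_\Delta$. Let $S$ be a Sylow subgroup of $G^\delta_\Delta$. Choose $k>m$ so large that the following hold.
\begin{enumerate}
\item[(i)] $N_\Gamma(\Delta[k-m])=N_\Gamma(\Delta)$.
\item[(ii)] No conjugate of $\Delta[k-m]$ lies in $\Delta_j$ for $j<i$.
\item[(iii)] There is a slice $R\le S$ with $RA=S$ and $R\cap A=A[k]$.
\end{enumerate}
Conditions (i) and (iii) come from \eqref{eq:normalizer} and Lemma \ref{lem:slice}. If (ii) failed for all $k$, then for some $j<i$ the decreasing closed sets $\{\gamma\in\Gamma:\Delta[n]^\gamma\le\Delta_j[n]\}$ would all be non-empty. A common point would conjugate $\Delta$ into $\Delta_j$, and so onto $\Delta_j$ by the ordering of the ranks. This is excluded by hypothesis.

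Using (Y1), define
\[ \sigma\colon E(G,Y)\xrightarrow{\res}E(L,Y)\xrightarrow{\Phi^{A[k]}}E(L/A[k],Y^{A[k]})\longrightarrow E(L/A[k],Y_{\Delta[k]}), \]
where the last map collapses the other components to the basepoint. We compute $\sigma t_j$ for $j\le i$.

Put $L'=G_{\Delta_j}$. Let $\mathcal G$ be the family of finite graphs in $L'\times K$ that have a $K$-conjugate $\Theta$ with $|\Theta:\Theta\cap\Delta_j|\le p^m$, and put $Y'=E\mathcal G/K$. Every finite $p$-subgroup that fixes a point in the total space of the $K$-bundle over $Y_{\Delta_j}\times E\F_{\le m}$ belongs to $\mathcal G$. So the classifying map of this bundle lifts to $Y'$. By Lemma \ref{lem:replace}(a) for the $L'$-space $Y'$, the map $t_j$ factors as
\[ \bX(\Delta_j,m)\to E(L',Y')\to E(L',Y)\xrightarrow{\tr}E(G,Y). \]

Since $L\ge C_G(A[k])$, the manifold $(G/L')^{A[k]}$ is a finite disjoint union of $L$-orbits. As $\Phi^{A[k]}\tau_{G/L'}$ is the Pontryagin--Thom map of this manifold, $\sigma\circ\tr$ is a sum with one term for each orbit. The term for the orbit of $gL'$ consists of conjugation by $g$, restriction to $L\cap gL'g^{-1}$, the map $\Phi^{A[k]}$, the collapse onto $Y_{\Delta[k]}$, and a transfer.

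On $E(L',Y')$ this term is null unless the conjugate of $Y'$ has an $A[k]$-fixed point over $Y_{\Delta[k]}$, that is, unless $\Delta[k]^g\in\mathcal G$. A subgroup of index at most $p^m$ in $\Delta[k]$ contains $\Delta[k-m]$, because $\Delta$ is divisible. So a non-zero term requires $\Delta[k-m]^\gamma\le\Delta_j$ for some $\gamma\in\Gamma$ lying over $g$.

For $j<i$ this contradicts (ii), and so $\sigma t_j=0$. For $j=i$ it forces $\gamma$ to normalize $\Delta[k-m]$, and then $g\in L$ by (i). Only the orbit of the identity coset contributes, and this orbit is a point. Thus $\sigma t_i$ is $\infl\colon\bX(\Delta,m)\to E(L,Y)$ followed by $\Phi^{A[k]}$ and the collapse.

Let $\sigma'$ be $\sigma$ followed by restriction to $R/A[k]$. By (Y3) its target is $E(S/A,Y_\Delta)$. It is continuous, because its restriction to any finite subgroup of $R/A[k]$ factors through restriction to a finite subgroup of $G$. Since $\Phi^{A[k]}$ commutes with restriction and is left inverse to inflation, $\sigma't_i$ is the composite
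\[ \bX(\Delta,m)\xrightarrow{\res}E(S/A,Y_\Delta\times E\F_{\le m})\longrightarrow E(S/A,Y_\Delta). \]
The first map has a retraction by Lemma \ref{lem:replace}(b), and its target has finite type. The second has a continuous retraction by Lemma \ref{lem:continuous}. Composing these retractions with $\sigma'$ gives $r_i$.
\end{proof}

\section{The approximation theorem}\label{sec:approximation}

Let $N$ be a maximal $p$-toral subgroup of $G$, with identity component $\bar T$ and discrete approximation $S$. Put $T=S^\circ=\bar T[\infty]$, and let $S_n$ be as in Section \ref{sec:splittings}. Restriction $E(N,Y)\to E(S,Y)$ is a continuous equivalence, and so a homeomorphism on the compact groups $V_j$. We identify these two spectra, and write $\rho_n\colon E(S,Y)\to E(S_n,Y)$ for restriction.

Fix a dense collection $\C$. We first show that certain maps into $E(S,Y)$ factor through blocks after transfer to $G$.

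\begin{lemma}\label{lem:factor}
Let $\Delta\le T\times K$ be a graph with image $A$, and put $S'=S\cap G_\Delta$. Then
\[ D=E\bigl(S'/A,\;Y_\Delta\times E\F(T/A)\bigr) \]
has finite type, and $\tr_N^G\circ\tr_{S'}^S\circ\infl\colon D\to\bE$ factors through $t\colon\bX(\Delta^\circ,m)\to\bE$ for some $m$.
\end{lemma}
\begin{proof}
Note that $T\le S'$. Subgroups in $\F(T/A)$ have order at most $|S/T|$, so $D$ has finite type by Proposition \ref{prop:bounded}. Put $p^m=|S/T|\,|A/A^\circ|$ and $X=Y_{\Delta^\circ}\times E\F_{\le m}$. By (Y2), the map $\infl\colon D\to E(S',Y)$ factors through $\infl\colon E(S'/A^\circ,X)\to E(S',Y)$.

Put $L=G_{\Delta^\circ}$, with its discretization $L^\delta=JZ[\infty]$, and put $M=S'\bar T\le N\cap L$. Then $S'$ is a discrete approximation of the $p$-toral group $M$, and $S/S'=N/M$. So $\tr_N^G\tr_{S'}^S$ corresponds to $\tr_M^G=\tr_L^G\tr_M^L$.

Since $Z\le\bar T$, the group $M^\delta=(M\cap J)Z[\infty]$ is a discretization of $M$, and $L^\delta/M^\delta=L/M$. A maximal $p$-toral subgroup of $M\cap J$ surjects onto the $p$-toral group $M/Z$. So a Sylow subgroup of $M^\delta$ is a discrete approximation of $M$, and is conjugate to $S'$ in $M$. After conjugating $L^\delta$ by an element of $M$, which does not change the block, we may assume that this Sylow subgroup is $S'$. We obtain a commutative diagram
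\[
\begin{CD}
E(S'/A^\circ,X)@>>>E(M^\delta/A^\circ,X)@>{\tr}>>E(L^\delta/A^\circ,X)\\
@V{\infl}VV @V{\infl}VV @V{\infl}VV\\
E(S',Y)@>>>E(M^\delta,Y)@>{\tr}>>E(L^\delta,Y),
\end{CD}
\]
where the left horizontal maps are the retractions of Lemma \ref{lem:replace}(b). By Lemma \ref{lem:replace}(a), restriction identifies both $E(M^\delta,Y)$ and $E(S',Y)$ with $E(M,Y)$. So the lower left map is the inverse of restriction, and the bottom row is $\tr_M^L$. The upper right corner is $\bX(\Delta^\circ,m)$.
\end{proof}

Fix $n$. Call a conjugacy class $\eta$ of types for the $S$-space $Y$ \emph{good} if there are a graph $\Delta\le T\times K$ with $\Delta^\circ\in\C$ and a continuous map $s_\eta\colon E(S,Y)\to D$ such that
\[ \rho_ne_\eta=\rho_n\,a_\eta\,s_\eta ,\qquad\text{where } a_\eta=\tr_{S'}^S\circ\infl\colon D\to E(S,Y). \]
Here $S'$ and $D$ are as in Lemma \ref{lem:factor}. The next proposition is the central step. The idea is that all subgroups near a given $A\le T$ meet a slice in the same finite subgroup, so restriction to the slice does not distinguish them from $A$.

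\begin{proposition}\label{prop:good}
There is a level at which every conjugacy class of types is good.
\end{proposition}
\begin{proof}
By (Y1), the classes of level $l$ are the $(S\times K)$-conjugacy classes of graphs in $T[l]\times K$. There are finitely many, and restriction to level $l$ is given by $\Theta\mapsto\Theta[l]$. A class $\zeta$ that restricts to a good class $\eta$ is good, since $e_\zeta=e_\eta e_\zeta$.

So if the proposition fails, there is a compatible sequence of classes, one at each level, none of which is good. Conjugating successively, we represent them by the subgroups $\Delta[l]$ of a single graph $\Delta\le T\times K$. We will show that the class of $\Delta[l]$ is good for some $l$.

\smallskip\noindent\emph{Step 1: choice of a slice.}
Put $\Pi=N_{S\times K}(\Delta)$. Its image in $S$ is $S'=S\cap G_\Delta$. Write $S'_j=S'\cap S_j$. Choose $k\ge n$ so large that $\Delta=\Delta^\circ\Delta[k]$, that $N_{S\times K}(\Delta[k])=\Pi$, and that there is a slice $R\le S'$ with
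\[ S'_n\le R,\qquad RA=S',\qquad R\cap A=A[k]. \]
Put $l=k+1$. For every subgroup $B\le T$,
\begin{equation}\label{eq:near}
 B[l]=A[l]\quad\Longrightarrow\quad B\cap R=A[k].
\end{equation}
Indeed, $(B\cap R)[l]=A[l]\cap R=A[k]$, so $B\cap R$ has no element of order $p^{k+1}$.

\smallskip\noindent\emph{Step 2: moving $\Delta^\circ$ into $\C$.}
The group $\Pi$ acts on $\Delta^\circ\cong A^\circ$ through the finite $p$-group $S'/T$. By density there is a $\Delta'\in\C$ normalized by $\Pi$ with $\Delta'\le(\Delta^\circ)^\square$ and $\Delta'[l]=\Delta^\circ[l]$. Then $\Delta''=\Delta'\Delta[k]$ is an abelian subgroup of $T\times K$ with $\Delta''[l]=\Delta[l]$. In particular it is a graph. Its normalizer in $S\times K$ contains $\Pi$ and normalizes $\Delta[k]$, so it equals $\Pi$.

The image $A''$ of $\Delta''$ in $T$ satisfies $A''\cap R=A[k]$, by \eqref{eq:near}. It has the same rank as $A$, so $(R\cap T)A''=T$, and hence $RA''=S'$. We may therefore replace $\Delta$ by $\Delta''$ without changing $\Delta[l]$, $S'$ or the properties of $R$. From now on $\Delta^\circ\in\C$.

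\smallskip\noindent\emph{Step 3: passage to the stabilizer.}
The type of $\Delta[l]$ has stabilizer $S'$ in $S$. Let $\eta$ be its conjugacy class, and let $e'$ be the idempotent of $E(S',Y)$ that it defines. For $j\ge l$, the $S$-classes of types of level $j$ restricting into $\eta$ correspond bijectively to the $S'$-classes of types restricting to that of $\Delta[l]$. The stabilizers of the latter types lie in $S'$.

By Lemma \ref{lem:types}(a), the transfer from $S'_j$ to $S_j$ therefore maps the image of $e'$ by an equivalence onto the image of $e_\eta$. These transfers commute with restriction, because $S_jS'=S$. Inverting them level by level gives a continuous map $h\colon E(S,Y)\to E(S',Y)$ with
\begin{equation}\label{eq:stabilizer}
 e_\eta=\tr_{S'}^S\,e'\,h .
\end{equation}

\smallskip\noindent\emph{Step 4: restriction to the slice.}
For $j\ge l$ put $R_j=R\cap S_j$, so that $R_jT[j]=S'_j$. By \eqref{eq:near}, every type occurring in the image of $e'$ has the same restriction to $(R_j,R\cap T[j])$, namely $\theta=(A[k],Y_{\Delta[k]})$. This type is invariant under $R_j$, so $\iota_\theta$ is inflation.

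By Lemma \ref{lem:types}(b), the map $\res^{S'_j}_{R_j}e'$ factors through $\iota_\theta$. The factorization is unique, since $\iota_\theta$ is split injective, and so it is compatible with restriction as $j$ varies. In the limit we obtain a continuous map
\[ s'\colon E(S',Y)\to E\bigl(R/A[k],\;Y_{\Delta[k]}\times E\F((R\cap T)/A[k])\bigr) \]
whose composite with inflation to $R$ is $\res^{S'}_Re'$.

The isomorphism $R/A[k]\cong S'/A$ carries $(R\cap T)/A[k]$ to $T/A$. By (Y3) it identifies the target of $s'$ with $D$. Under this identification, inflation to $R$ becomes $\infl\colon D\to E(S',Y)$ followed by restriction to $R$. Hence
\begin{equation}\label{eq:slice}
 \res^{S'}_R\,e'=\res^{S'}_R\circ\infl\circ s' .
\end{equation}

Finally, $\rho_n\tr_{S'}^S=\tr_{S'_n}^{S_n}\res^{S'}_{S'_n}$ factors through $\res^{S'}_R$, because $S'_n\le R$. So \eqref{eq:stabilizer} and \eqref{eq:slice} give $\rho_ne_\eta=\rho_n\,a_\eta\,s'h$, and $\eta$ is good.
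\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:approximation}]
Write $\tr=\tr_N^G\colon E(S,Y)\to\bE$. As in the proof of Lemma \ref{lem:replace}(b), $u=\tr\circ\res$ is a self-equivalence of $\bE$. It is continuous, and so is its inverse, by compactness. Since $\tr$ is continuous, we can choose $n$ such that $\tr$ carries the kernel of $\rho_n$ on $V_jE(S,Y)$ into $U_j$, for each of the given $j$.

Let $\eta$ run over the classes at the level provided by Proposition \ref{prop:good}. The $e_\eta$ sum to $1$, so $\rho_n(1-\sum_\eta a_\eta s_\eta)=0$. Hence
\[ 1-\sum_\eta(\tr a_\eta)(s_\eta\res u^{-1})=\tr\Bigl(1-\sum_\eta a_\eta s_\eta\Bigr)\res u^{-1} \]
carries $V_j\bE$ into $U_j$. By Lemma \ref{lem:factor}, $\tr a_\eta=tb_\eta$ for a map $b_\eta$ into a block of a member of $\C$. Let $s$ have components $b_\eta s_\eta\res u^{-1}$.
\end{proof}

\section{Stable maps between classifying spaces}\label{sec:maps}

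We now combine the two structural theorems. The retractions must be chosen so that each one recovers what the previous one sees.

\begin{theorem}\label{thm:product}
Let $\C$ be a dense collection of toral graphs with countably many conjugacy classes. Then $\bE\simeq\prod\bB(\Theta)$, where the product runs over the conjugacy classes of graphs with $\Theta^\circ\in\C$.
\end{theorem}
\begin{proof}
Let $\Delta_1,\Delta_2,\dots$ be a finite or infinite list of representatives for $\C$, and put $\bX_k=\bigvee_{a\le k}\bX(\Delta_a,k)$. These spectra form a direct system over $\bE$, and the map $t$ on any block of a member of $\C$ factors through one of them.

Let open subgroups $U_j\le V_j\bE$ be given for finitely many $j$. For large $k$, Theorem \ref{mthm:approximation} gives a continuous $s\colon\bE\to\bX_k$ such that $1-ts$ carries $V_j\bE$ into $U_j$. Theorem \ref{mthm:retraction} gives a continuous retraction $r'$ of $t\colon\bX_k\to\bE$. Put $r=s+(1-st)r'$. Then
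\[ rt=1\qquad\text{and}\qquad 1-tr=(1-ts)(1-tr'). \]
So $r$ is a continuous retraction such that $1-tr$ carries $V_j\bE$ into $U_j$.

The kernel of a continuous retraction on $V_j\bE$ is open, and $V_j\bE$ has a countable basis of open subgroups. We can therefore choose inductively $k_1<k_2<\cdots$ and continuous retractions $r_i$ of $t_i\colon\bX_{k_i}\to\bE$ such that
\begin{enumerate}
\item[(i)] $r_it_{i+1}r_{i+1}=r_i$ on $V_j\bE$ for $|j|\le i$, and
\item[(ii)] $t_ir_iv$ converges to $v$ for every $j$ and every $v\in V_j\bE$.
\end{enumerate}
Let $c_i\colon\bX_{k_i}\to C_i$ be the cofibre of $\bX_{k_{i-1}}\to\bX_{k_i}$, where $\bX_{k_0}=0$. By Lemma \ref{lem:block}, $\prod_iC_i$ is the product in the statement. We show that
\[ f=(c_ir_i)_i\colon\bE\to\prod_iC_i \]
is bijective on each $V_j$. As both sides are $p$-complete, this suffices.

The map $f_i=(c_ar_at_i)_{a\le i}\colon\bX_{k_i}\to\prod_{a\le i}C_a$ has last component $c_i$, and its other components restrict to $f_{i-1}$ on $\bX_{k_{i-1}}$. By induction, each $f_i$ is an equivalence. So $V_jf$ has dense image. It is continuous with compact source, and hence surjective.

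Suppose that $v\in V_j\bE$ and $fv=0$, and let $i>|j|$. Since $c_{i+1}r_{i+1}v=0$, the element $r_{i+1}v$ is the image of some $w\in V_j\bX_{k_i}$. By (i) we have $r_iv=r_it_iw=w$, and so $t_{i+1}r_{i+1}v=t_ir_iv$. The sequence in (ii) is therefore eventually constant, and $v=t_ir_iv$. Then $f_ir_iv=0$, so $r_iv=0$ and $v=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mthm:all} and \ref{mthm:closed}]
Apply Theorem \ref{thm:product} to the two collections of Proposition \ref{prop:dense}. For the geometric collection, Lemma \ref{lem:geometric} identifies the index set and the factors.
\end{proof}

For example, let $G=SU(2)$ and $K=1$, let $p$ be odd, and let $M$ be the normalizer of a maximal torus. Up to conjugacy, the $p$-toral subgroups are the trivial group, the torus, and one cyclic group of order $p^k$ for each $k\ge1$. Their Weyl groups are $G$, a group of order $2$, and copies of $M$. So, $p$-adically,
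\[ D(BSU(2)_+)\simeq BSU(2)^{\mathrm{ad}}\times\Sph\times\prod_{k\ge1}BM^{\mathrm{ad}} . \]

We end with the integral homotopy type of the dual of $BG$. Spectra are no longer implicitly completed, and we write $\bB_p$ for the spectrum of Definition \ref{def:B} at the prime $p$.

\begin{corollary}\label{cor:dual}
For a compact Lie group $G$ there is an equivalence
\[ D(BG_+)\simeq\Sph\times\prod_p\prod_{[P]}\bB_p(P)\times\prod_{i>0}\Sigma^{-i-1}H\bigl(H^i(BG;\widehat\Z/\Z)\bigr). \]
For each $p$, the index $[P]$ runs over the classes in Theorem \ref{mthm:all} for $K=1$, omitting the class of a discrete approximation of a maximal $p$-toral subgroup.
\end{corollary}
\begin{proof}
The Weyl group of a maximal $p$-toral subgroup is finite of order prime to $p$. By Lemma \ref{lem:geometric}, the omitted factor is $\Sph^\wedge_p$. Theorem \ref{mthm:all} thus gives
\[ \Sph^\wedge_p\times F(BG,\Sph^\wedge_p)\simeq\Sph^\wedge_p\times\prod_{[P]}\bB_p(P). \]
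The endomorphism ring of $\Sph^\wedge_p$ is local, so this factor can be cancelled. In particular $F(BG,\Sph^\wedge_p)$ is connective, since each $\bB_p(P)$ is connective by Lemma \ref{lem:tower}.

The cofibre sequence $\Sph\to\prod_p\Sph^\wedge_p\to H(\widehat\Z/\Z)$ gives a cofibre sequence
\[ F(BG,\Sph)\to\prod_pF(BG,\Sph^\wedge_p)\to\prod_{i>0}\Sigma^{-i}H\bigl(H^i(BG;\widehat\Z/\Z)\bigr). \]
The second map is null, because its source is connective and its target has homotopy only in negative degrees. The result follows from $D(BG_+)\simeq\Sph\times F(BG,\Sph)$.
\end{proof}

\end{document}
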